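\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,framed}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\tO}{\widetilde O}
\newcommand{\cM}{\mathcal M}
\newcommand{\ii}{\mathrm i}
\begin{document}
\title{A Multilevel Correction Method for the Inertia and the Eigenvalues of Integer Matrices in Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper develops a multilevel correction method that computes the inertia of a symmetric $n\times n$ matrix with $\ell$-bit integer entries in $\tO(n^\omega\ell)$ bit operations. Up to logarithms this is the cost of one matrix product. In particular, positive semidefiniteness can be decided exactly at this cost. The method is deterministic for nonsingular matrices and of Las Vegas type for singular ones. For a nonsingular matrix it also gives all eigenvalues, however small, with relative error $2^{-p}$ in $\tO(n^\omega(\ell+p))$ bit operations. Only linear systems are solved at full dimension and high precision. The eigenvalue problems are solved in dimensions that halve whenever the precision doubles.
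\end{abstract}

{\bf Keywords.} Inertia, positive semidefiniteness, eigenvalue problem, multilevel correction method, high-order lifting, bit complexity

{\bf AMS Subject Classification:} 65F15, 65Y20, 68W30, 15B36

\section{Introduction}
The inertia of a real symmetric matrix consists of the numbers of its positive, negative and zero eigenvalues. It decides whether a quadratic function is convex, whether a point is feasible for a semidefinite program, and how many eigenvalues lie in a given interval. For integer data these are exact questions, and their cost is measured in bit operations. A product of two matrices of order $n$ with $\ell$-bit entries costs $\tO(n^\omega\ell)$ bit operations. Elimination creates numbers with about $n\ell$ bits and costs $n$ times more. This extra factor has been removed for linear systems and the determinant \cite{St05,BLS19}, for the rank \cite{St09} and for the Smith form \cite{BLS20}.

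The inertia is missing from this list. The sign of the determinant gives only the parity of the number of negative eigenvalues. The fastest method known to us applies Descartes' rule to the characteristic polynomial, computed by the randomized algorithm of Kaltofen and Villard \cite{KV}. Its exponent in $n$ is $3.2$ with classical multiplication and about $2.70$ with the fast multiplication used in \cite{KV}, where $\omega\approx2.38$. The best deterministic bound that we know is $\tO(n^{\omega+1}\ell)$. The certificates of \cite{KNS,DK} make a claim of semidefiniteness cheap to check, but not to find. Numerical eigensolvers reach matrix multiplication time for a moderate absolute error (see, e.g., \cite{BGKS,Shah,Sob}). An eigenvalue of an integer matrix can be as small as $2^{-\Omega(n\ell)}$, however, so they also lose a factor $n$. Efficient methods with high relative accuracy need special structure (see, e.g., \cite{Dem}). To the best of our knowledge, it has remained open whether the inertia, or even positive definiteness, can be determined in $\tO(n^\omega\ell)$ bit operations, with or without randomization.

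We show that it can (Theorem \ref{thm:inertia}), and that for a nonsingular matrix the same cost gives the leading digits of every eigenvalue (Theorem \ref{thm:main}). The guiding idea comes from the finite element method of Hong, Xie and Xu \cite{HXX}, which builds on the multilevel correction scheme \cite{LinXie}. There, only linear problems are solved on fine meshes. Their solutions enter an eigenvalue problem of low dimension, and the error caused by this reduction is of higher order. We replace the mesh size by the working precision. Since a nonzero determinant is at least $1$ in modulus, only about $n\ell/b$ eigenvalues can be smaller than $2^{-b}$. So an eigenvalue problem of about that dimension should suffice at precision $b$. The main difficulty is to set it up, because the linear systems involved are themselves exponentially ill conditioned.

Several ingredients have earlier sources. Trading dimension against precision and high-order lifting are due to Storjohann \cite{St05}, and Lemma \ref{lem:lift} is a real version of his lifting. The closest earlier work is \cite{BLS19}, where an integer matrix is made well conditioned in the $2$-adic sense. Our Algorithm $A$ is a counterpart for the real absolute value. Improving the condition by exact column operations goes back to Clarkson \cite{Cl}, and related iterated preconditioning is studied in \cite{Rump}. Low rank additive modification, followed by a small Schur complement in high precision, appears in \cite{Pan}. The reduction in Lemma \ref{lem:reduce} is of Weinstein--Aronszajn type \cite{WS}, and Lemma \ref{lem:mark} uses a weak form of restricted invertibility \cite{BT}.

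Section 2 introduces the notation and the algorithms. Section 3 proves their accuracy and Section 4 bounds their cost. Section 5 contains examples, and Section 6 lists what is left open.

\section{Multilevel correction method for integer matrices}
Throughout, $n\ge2$, logarithms have base $2$, $\|\cdot\|$ is the spectral norm and $\preceq$ is the Loewner order. A matrix has $b$-bit entries if they are binary numbers with at most $b$ digits on each side of the point. The constant $\omega$ is $3$, or any fixed number in $(2,3)$ above the exponent of matrix multiplication. Thus matrices of order $k$ with $b$-bit entries can be multiplied in $\tO(k^\omega b)$ bit operations, where $\tO$ hides powers of logarithms of the parameters. The constants in $O(\cdot)$ never depend on the input or on the level.

\subsection{Preliminaries}
For symmetric $P$, let $N(P,\eta)$ be the number of eigenvalues strictly below $\eta$, and let $\nu(P)=N(P,0)$. Eigenvalues are ordered increasingly. For $\cM\subset\{1,\dots,n\}$, the matrix $G_\cM$ consists of the columns of the identity indexed by $\cM$, and $I_\cM=G_\cM G_\cM^\top$. We use Haynsworth's formula \cite{Hay}: the inertia of a symmetric matrix is the sum of the inertias of a nonsingular diagonal block and of its Schur complement.

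Fix an integer $L\ge\lceil\log n\rceil^3$. The precision and the dimension on level $j$ are
\[
b_j=2^jL,\qquad k_j=2^{-j}n,\qquad 0\le j\le J:=\lfloor\log n\rfloor+1 .
\]
Note that $k_jb_j=nL$ and $k_J<1$. Let $r_j(F)$ be the number of singular values of $F$ strictly below $2^{-b_j}$.

\begin{lemma}\label{lem:count}
If $F\in\mathbb Z^{n\times n}$ is nonsingular and $\|F\|\le2^L$, then $r_j(F)\le k_j$.
\end{lemma}
\begin{proof}
We have $1\le|\det F|\le2^{-b_jr_j(F)}\,2^{nL}$.
\end{proof}

We need two results on dense computations with absolute error.

\begin{lemma}[\cite{Sob,BP}]\label{lem:eig}
Let $S$ be symmetric of order $k$ with $O(b)$-bit entries, where $b\ge\log(2k)$. Its ordered eigenvalues can be computed deterministically within $2^{-b}$ in $\tO(k^\omega b)$ bit operations.
\end{lemma}
This combines two published results. Sch\"onhage's reduction to tridiagonal form is backward stable, and needs $\tO(k^\omega)$ floating point operations on $O(b)$ bits \cite{Sob}. The tridiagonal eigenvalue problem then costs $\tO(k^2b)$ bit operations \cite{BP}.

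The second result is the logarithmic stability of block elimination \cite{DDH}. We recall the argument in the form that we use.

\begin{lemma}\label{lem:inv}
Let $P$ be symmetric of order $k$ with $O(b)$-bit entries, where $b\ge\log(2k)$ and $2^{-b}I\preceq P\preceq2^bI$. In $\tO(k^\omega b)$ bit operations one can compute $X$ with $O(b)$-bit entries and $\|X^\top PX-I\|\le2^{-b}$, and also $P^{-1}$ within $2^{-b}$.
\end{lemma}
\begin{proof}
Split $P$ into four blocks of about equal order. Compute $X_1$ for $P_{11}$ recursively, put $E=X_1X_1^\top P_{12}$, and compute $X_2$ for $S=[-E^\top,I]\,P\,[-E^\top,I]^\top$ recursively. Return
\[
X=\begin{pmatrix}X_1&-EX_2\\0&X_2\end{pmatrix}.
\]
Suppose that the residuals of the recursive calls and the rounding unit are at most $\varepsilon$. Then $\|P_{12}-P_{11}E\|\le2^{O(b)}\varepsilon$. Hence $S$ is within $2^{O(b)}\varepsilon$ of the Schur complement, and $X$ has residual at most $2^{O(b)}\varepsilon$. Principal submatrices and Schur complements have their spectra in the spectral interval of $P$. So, with a suitable rounding unit $2^{-O(b\log(2k))}$, the matrices at depth $d$ have spectra in $[2^{-b-d},2^{b+d}]$ and the final residual is at most $2^{-3b}$. Round $X$ to $O(b)$ bits and note that $\|XX^\top-P^{-1}\|\le\|P^{-1}\|\,\|X^\top PX-I\|$. The cost satisfies $C(k)=2C(k/2)+\tO(k^\omega b)$.
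\end{proof}

\subsection{Multilevel correction algorithm}
The algorithms use three modules.
\begin{itemize}
\item $\textsf{ESOLVE}(S,M,\varepsilon)$ returns the ordered eigenvalues of $Sy=\theta My$ within $\varepsilon$, where $S$ is symmetric and $M\succ0$.
\item $\textsf{LSOLVE}(F,B,b)$ returns $F^{-1}B$ within $2^{-b}$, where $F$ and $B$ are integer matrices and $\|F^{-1}\|\le2^b$.
\item $\textsf{MARK}(P,r,\eta)$ takes $P\succeq0$ and $0<\eta\le1$ with $N(P,\eta)\le r$. It returns a set $\cM$ with $|\cM|=O(r)$ and $P+I_\cM\succeq2^{-O(\log^2n)}\eta I$.
\end{itemize}

The first algorithm appends integer combinations of the columns of $F$ until the resulting wide matrix is well conditioned. The constant $c_1$ is fixed in Lemma \ref{lem:ind}.

\begin{framed}
\begin{center}\textbf{Algorithm $A$}\end{center}
Given $F\in\mathbb Z^{n\times n}$ with $\|F\|\le2^L$, set $H_0=F$ and $\eta_0=2^{-2L}$. Write $P_j=H_jH_j^\top$. For $j=0,\dots,J-1$:
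\begin{enumerate}
\item Set $\cM_j=\textsf{MARK}(P_j,\lfloor k_j\rfloor,\eta_j)$ and $G_j=G_{\cM_j}$.
\item With $\tau_j=2^{-2b_{j+1}}$, compute an integer matrix $Y_j$ whose entries differ by at most $1$ from those of
\[
Y_j^*=H_j^\top\big(P_j+\tau_jG_jG_j^\top\big)^{-1}G_j .
\]
\item Set $H_{j+1}=[H_j,\,H_jY_j]$, computed exactly, and $\eta_{j+1}=2^{-c_1\lceil\log n\rceil^2}\eta_j$.
\end{enumerate}
Finally set $\cM_J=\emptyset$, so that $G_J$ has no columns.
\end{framed}

The second algorithm approximates the eigenvalues $\lambda_1\le\dots\le\lambda_n$ of $A$. Products with inverses are evaluated by \textsf{LSOLVE}. The constant $c_2$ is fixed in Lemma \ref{lem:shift}.

\begin{framed}
\begin{center}\textbf{Algorithm $B$}\end{center}
Given a nonsingular symmetric $A\in\mathbb Z^{n\times n}$ with $\|A\|\le2^L$ and an integer $1\le p\le L$, set $\delta=2^{-p-4}$ and $w_j=\delta\,2^{-c_2b_j}$.
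\begin{enumerate}
\item Run Algorithm $A$ with $F=A$.
\item For $0\le j<J$, compute within $1/(20n^3)$ the eigenvalues of
\[
-\operatorname{Im}\,G_j^\top\big(A+\ii G_jG_j^\top\big)^{-1}G_j .
\]
Choose $t_j\in\{1,\dots,|\cM_j|+1\}$ such that $1/(1+t_j^2)$ has distance at least $1/(10n^3)$ from all computed values. Set $F_j=A+t_jG_jG_j^\top$, and set $F_J=A$.
\item Compute $\nu_0=\nu(F_0)$. For $0\le j<J$, write the diagonal matrix $F_j-F_{j+1}$ as $E_jD_jE_j^\top$, where $D_j$ is diagonal and nonsingular and $E_j$ consists of columns of the identity. Set
\[
S_j=D_j^{-1}+E_j^\top F_{j+1}^{-1}E_j,\qquad \nu_{j+1}=\nu_j+\nu(-D_j)-\nu(-S_j).
\]
\item Compute $(\tilde\lambda_m)=\textsf{ESOLVE}(A,I,\delta w_0)$, and accept $\tilde\lambda_m$ if $|\tilde\lambda_m|\ge w_0/2$.
\item For $j=0,\dots,J-1$, let $Z_j=F_j^{-1}G_j$ and compute
\[
(\tilde\theta_m)=\textsf{ESOLVE}\big(t_j^{-1}I-G_j^\top Z_j,\ Z_j^\top Z_j,\ \delta w_{j+1}\big).
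\]
For each $m$ not yet accepted, set $\tilde\lambda_m=\tilde\theta_{m-\nu_j}$ and accept it if $|\tilde\lambda_m|\ge w_{j+1}/2$.
\end{enumerate}
\end{framed}

\begin{remark}
Steps 1--3 already give the inertia. The matrix $Z_j$ is one inverse iteration applied to the coarse space spanned by $G_j$. The small eigenvalue problems in \cite{HXX} have a fixed dimension. Here the dimension has to decrease with the level, since every arithmetic operation becomes more expensive.
\end{remark}

\subsection{Error estimate for the reduced eigenvalue problem}
The reduced problem in step 5 reproduces the small eigenvalues of $A$ up to a term of second order, and it preserves their indices.

\begin{lemma}\label{lem:reduce}
Let $A$ be symmetric, $G=G_\cM$ and $t>0$, and let $F=A+tGG^\top$ be nonsingular. Put $Z=F^{-1}G$, and let $\theta_1\le\dots\le\theta_{|\cM|}$ be the eigenvalues of the pencil $(t^{-1}I-G^\top Z,\,Z^\top Z)$. If $|\lambda_m|\,\|F^{-1}\|\le1/2$, then $1\le m-\nu(F)\le|\cM|$ and
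\begin{equation}\label{eq:reduce}
|\theta_{m-\nu(F)}-\lambda_m|\le2\|F^{-1}\|\,\lambda_m^2 .
\end{equation}
\end{lemma}
\begin{proof}
Put $x=\lambda_m$. The matrix $F-xI$ has the same inertia as $F$. The two Schur complements of
\[
\begin{pmatrix}F-xI&G\\G^\top&t^{-1}I\end{pmatrix}
\]
are $A-xI$ and $S(x)=t^{-1}I-G^\top(F-xI)^{-1}G$. Hence they have the same nullity, and $\nu(A-xI)=\nu(F)+\nu(S(x))$. Let $M=Z^\top Z$. Since the $m$th eigenvalue of $A-xI$ is zero, the index $m-\nu(F)$ lies between $1$ and $|\cM|$, and the eigenvalue of $M^{-1/2}S(x)M^{-1/2}$ with this index is zero. Moreover,
\[
S(x)=S(0)-xM-xZ^\top\big[(I-xF^{-1})^{-1}-I\big]Z .
\]
The bracket has norm at most $2|x|\,\|F^{-1}\|$, and $\|ZM^{-1/2}\|=1$. Weyl's inequality gives \eqref{eq:reduce}.
\end{proof}

\section{Convergence analysis}
We first construct \textsf{MARK}. We then prove by induction that each level of Algorithm $A$ halves the bound on the number of small singular values.

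\subsection{Properties of the marking step}
\begin{lemma}\label{lem:mark}
Let $P\succeq0$ be an integer matrix of order $n$ with $\|P\|\le2^{O(L)}$. Let $2^{-O(L)}\le\eta\le1$, and let $r\le n$ be an integer with $N(P,\eta)\le r$. Then $\textsf{MARK}(P,r,\eta)$ can be performed deterministically in $\tO(n^\omega L)$ bit operations.
\end{lemma}
\begin{proof}
If $r=0$, return the empty set. Otherwise let $\eta'$ be the largest power of two not exceeding $\eta/(129n)$. We describe one round, which finds $\cM$ with
\begin{equation}\label{eq:round}
|\cM|\le r,\qquad N(P+I_\cM,\eta')\le(1-2^{-10})\,r .
\end{equation}
Put $Q^*=\eta'(P+\eta'I)^{-1}$. Approximating $\frac34Q^*$ by Lemma \ref{lem:inv}, we obtain a symmetric matrix $Q=(q_{ij})$ with $O(L)$-bit entries and $\frac12Q^*\preceq Q\preceq Q^*\preceq I$.

\textbf{Case 1:} $\operatorname{tr}Q<r/8$. Every eigenvalue of $P$ below $\eta'$ contributes more than $1/4$ to $\frac12\operatorname{tr}Q^*$. So $N(P,\eta')<r/2$, and we take $\cM=\emptyset$.

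\textbf{Case 2:} $\operatorname{tr}Q\ge r/8$. Let $\mathcal I=\{i:q_{ii}\ge1/(16n)\}$, so that $\sum_{i\in\mathcal I}q_{ii}\ge r/16$. Put $c_{ij}=q_{ij}^2/(q_{ii}q_{jj})$. Since $Q^2\preceq Q$, we have $\sum_{i\in\mathcal I}q_{ii}c_{ij}\le1$ for each $j$.

We select $m=\lceil r/512\rceil$ indices from $\mathcal I$, one at a time. Suppose that $s<r/512$ have been selected. By averaging with the weights $q_{ii}$, some $i\in\mathcal I$ satisfies
\[
\sum_{j\ \rm selected}c_{ij}\le16s/r<1/32 .
\]
Using approximate values of these sums, we select an index whose sum is at most $1/16$. It is new because $c_{ii}=1$. Updating the sums takes $O(n^2)$ arithmetic operations in total. Let $\cM$ be the selected set.

The matrix $\Gamma=(q_{ij}/\sqrt{q_{ii}q_{jj}})_{i,j\in\cM}$ satisfies $\|\Gamma-I\|_F^2\le m/8$. So at least $m/2$ of its eigenvalues are at least $1/2$. Therefore $G_\cM^\top QG_\cM$ has at least $m/2$ eigenvalues that are at least $1/(32n)$.

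Let $U$ be the span of the eigenvectors of $P$ with eigenvalues below $\eta$, and let $\Pi$ be the orthogonal projector onto $U$. Then $Q\preceq\Pi+I/(64n)$. Hence $\Pi G_\cM$ has at least $m/2$ singular values that are at least $1/(8\sqrt n)$. So there is a subspace $U'\subset U$ of dimension at least $m/2$ on which $\|u\|\le8\sqrt n\,\|G_\cM^\top u\|$. For $x=u+v$ with $u\in U'$ and $v\perp U$ we get
\[
\|x\|^2\le64n\big(\|G_\cM^\top x\|+\|v\|\big)^2+\|v\|^2
\le\frac{129n}{\eta}\,x^\top(P+I_\cM)x ,
\]
because $x^\top Px\ge\eta\|v\|^2$ and $\eta\le1$. These vectors form a subspace of codimension at most $r-m/2$. This proves \eqref{eq:round}.

Repeat the round with $P+I_\cM$, $\lfloor(1-2^{-10})r\rfloor$ and $\eta'$. After $O(\log n)$ rounds the count is zero and the threshold is at least $2^{-O(\log^2n)}\eta$. At most $2^{10}r$ indices have been selected, each $O(\log n)$ times. Their union has the required properties.
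\end{proof}

\subsection{Induction procedure}
Put $W_0=I$ and $W_j=[I,Y_0][I,Y_1]\cdots[I,Y_{j-1}]$, so that $H_j=FW_j$. For any fixed $c_1$ we have $\eta_j\ge2^{-O(L)}$, because $L\ge\lceil\log n\rceil^3$.

\begin{lemma}\label{lem:ind}
Let $F$ be nonsingular and let $c_1$ be a sufficiently large constant. Then $H_j$ has $O(n)$ columns, and for $0\le j\le J$,
\begin{gather}
N(P_j,\eta_j)\le r_j(F),\label{eq:ind1}\\
|\cM_j|=O(k_j),\qquad P_j+G_jG_j^\top\succeq2^{-O(L)}I,\label{eq:ind2}\\
\|H_j\|\le2^{O(L)},\qquad\|W_j\|\le2^{O(b_j)}.\label{eq:ind3}
\end{gather}
Moreover, $\|Y_j\|\le2^{b_{j+1}}+O(n)$ for $j<J$.
\end{lemma}
\begin{proof}
For $j=0$, \eqref{eq:ind1} holds with equality. Suppose that it holds up to level $j<J$. By Lemma \ref{lem:count} the calls of \textsf{MARK} up to this level are admissible. This gives \eqref{eq:ind2}, and more precisely
\begin{equation}\label{eq:marked}
P_j+G_jG_j^\top\succeq\eta^\circ I,\qquad\eta^\circ=2^{-O(\log^2n)}\eta_j ,
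\end{equation}
with a constant independent of $c_1$. The number of columns of $H_j$ is $n+\sum_{i<j}|\cM_i|=O(n)$. Hence $\|Y_j-Y_j^*\|=O(n)$.

We drop the index $j$ from $H,P,G,Y,Y^*$ and $\tau$. Since $H$ contains the columns of $F$, we have $P\succeq FF^\top\succ0$. The Woodbury formula gives
\begin{equation}\label{eq:theta}
HY^*=G\Theta,\qquad
\Theta=I-\tau G^\top(P+\tau GG^\top)^{-1}G=(I+\tau G^\top P^{-1}G)^{-1}.
\end{equation}
In particular $0\prec\Theta\preceq I$, and
\[
(Y^*)^\top Y^*\preceq G^\top(P+\tau GG^\top)^{-1}G\preceq\tau^{-1}I .
\]
This proves the bound for $Y$. Although $Y$ may be large, \eqref{eq:theta} shows that the new columns are small:
\[
\|HY\|\le\|G\Theta\|+\|H\|\,\|Y-Y^*\|\le1+O(n)\|H\| .
\]
So $\|H_j\|$ grows by a factor $O(n)$ per level. Together with $\|W_j\|\le\prod_{i<j}(1+\|Y_i\|)$, this gives \eqref{eq:ind3} on all levels reached.

It remains to prove \eqref{eq:ind1} for $j+1$. The eigenvalues of $\Theta$ below $1/2$ correspond to the eigenvalues of $G^\top P^{-1}G$ above $1/\tau$. By interlacing, their number is at most
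\[
N(P,\tau)\le N(FF^\top,\tau)=r_{j+1}(F).
\]
Consider the vectors $x$ for which $G^\top x$ is orthogonal to the corresponding eigenvectors of $\Theta$. They form a subspace of codimension at most $r_{j+1}(F)$, and on it $\|G^\top x\|\le2\|\Theta G^\top x\|$. By \eqref{eq:theta},
\[
\Theta G^\top x=(HY)^\top x-(Y-Y^*)^\top H^\top x .
\]
Thus \eqref{eq:marked} yields, on this subspace,
\[
\eta^\circ\|x\|^2\le\|H^\top x\|^2+4\|\Theta G^\top x\|^2
\le O(n^2)\big(\|H^\top x\|^2+\|(HY)^\top x\|^2\big)=O(n^2)\,x^\top P_{j+1}x .
\]
For $c_1$ large enough, the min-max principle gives \eqref{eq:ind1} for $j+1$. On the last level, \eqref{eq:ind2} follows from $r_J(F)=0$.
\end{proof}

We now take $F=A$ and show that the modified matrices $F_j$ have inverses of controlled size.

\begin{lemma}\label{lem:shift}
The choice of $t_j$ in Algorithm $B$ is always possible. There is an integer constant $c_2$ such that, for $0\le j\le J$,
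\[
\|(A+\ii G_jG_j^\top)^{-1}\|\le2^{c_2b_j},\qquad\|F_j^{-1}\|\le2^{c_2b_j}.
\]
\end{lemma}
\begin{proof}
Write $G=G_j$, $t=t_j$ and $C=A+\ii GG^\top$. Since $H_j^\top=W_j^\top A$, the estimates \eqref{eq:ind2} and \eqref{eq:ind3} give
\[
\|x\|\le\beta\big(\|Ax\|+\|G^\top x\|\big)\quad(x\in\mathbb C^n),\qquad1\le\beta=2^{O(b_j)} .
\]
If $Cx=y$, then $\|G^\top x\|^2=\operatorname{Im}x^*y\le\|x\|\,\|y\|$ and $\|Ax\|\le\|y\|+\|G^\top x\|$. Hence $\|x\|\le\beta\|y\|+2\beta\sqrt{\|x\|\,\|y\|}$, which implies $\|C^{-1}\|\le6\beta^2$. This also settles the case $j=J$.

Let $j<J$. The $|\cM_j|+1$ candidates $1/(1+t^2)$ are at least $1/(5n^3)$ apart. Each computed eigenvalue therefore excludes at most one of them, and $t$ exists.

Put $K=G^\top A^{-1}G$. Then $K_c:=G^\top C^{-1}G=K(I+\ii K)^{-1}$, and so $-\operatorname{Im}K_c=K^2(I+K^2)^{-1}$. For every eigenvalue $\kappa$ of $K$, the choice of $t$ gives
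\[
\frac1{20n^3}\le\Big|\frac{\kappa^2}{1+\kappa^2}-\frac1{1+t^2}\Big|
=\frac{|t\kappa+1|\,|t\kappa-1|}{(1+\kappa^2)(1+t^2)}
\le\frac{|1+t\kappa|}{\sqrt{1+\kappa^2}} .
\]
Thus the normal matrix $I+(t-\ii)K_c=(I+tK)(I+\ii K)^{-1}$ has an inverse of norm at most $20n^3$. Since $F_j=C+(t-\ii)GG^\top$, we have
\[
F_j^{-1}=C^{-1}-(t-\ii)\,C^{-1}G\big(I+(t-\ii)K_c\big)^{-1}G^\top C^{-1},
\]
and the second bound follows.
\end{proof}

\subsection{Main results of convergence}
\begin{theorem}\label{thm:conv}
In Algorithm $B$ we have $\nu_j=\nu(F_j)$ for all $j$, and in particular $\nu_J=\nu(A)$. Moreover $\|S_j^{-1}\|\le2^{O(b_j)}$. Every index $m$ is accepted, and the accepted value satisfies
\[
|\tilde\lambda_m-\lambda_m|\le2^{-p}|\lambda_m| .
\]
\end{theorem}
\begin{proof}
The two Schur complements of
\[
\begin{pmatrix}F_{j+1}&E_j\\E_j^\top&-D_j^{-1}\end{pmatrix}
\]
are $F_j$ and $-S_j$. Hence $\nu(F_j)+\nu(-D_j)=\nu(F_{j+1})+\nu(-S_j)$, which is the recursion of step 3. The entries of $D_j$ have modulus at most $n+1$, and
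\[
S_j^{-1}=D_j-D_jE_j^\top F_j^{-1}E_jD_j .
\]
So Lemma \ref{lem:shift} gives the bound for $S_j^{-1}$.

Suppose that an approximation satisfies
\begin{equation}\label{eq:test}
|\tilde\lambda-\lambda|\le2\delta|\lambda|+\delta w ,
\end{equation}
and recall that $\delta\le1/32$. If $|\tilde\lambda|\ge w/2$, then $w\le3|\lambda|$, so the relative error is at most $5\delta\le2^{-p}$. If $|\tilde\lambda|<w/2$, then $|\lambda|\le w$.

In step 4, \eqref{eq:test} holds with $w=w_0$. Assume that all indices left before level $j$ of step 5 satisfy $|\lambda_m|\le w_j$. Then $|\lambda_m|\,\|F_j^{-1}\|\le\delta$ by Lemma \ref{lem:shift}. Lemma \ref{lem:reduce} shows that $\tilde\theta_{m-\nu_j}$ exists and satisfies \eqref{eq:test} with $w=w_{j+1}$. So the accepted values are accurate, and the remaining indices satisfy $|\lambda_m|\le w_{j+1}$. None remains at the end, since $|\lambda_m|\ge1/\|F_J^{-1}\|>w_J$.
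\end{proof}

\section{Complexity analysis}
Let $L\le b=O(nL)$. We call a matrix \emph{$b$-thin} if it has $O(n)$ rows, $O(nL/b)$ columns and $O(b)$-bit entries. In particular, a matrix of order $O(n)$ with $O(L)$-bit entries is $L$-thin.

\begin{lemma}\label{lem:thin}
Let $X$ be $b'$-thin and let $Y$ be $b$-thin, with $b'=O(b)$. Then the product $XY$ costs $\tO(n^\omega L)$ bit operations. If $b'=b$, the same holds for $X^\top Y$.
\end{lemma}
\begin{proof}
Cut the entries of $Y$ into pieces of $b'$ bits and place the pieces in separate columns. This gives a $b'$-thin matrix. Put $k=\lceil nL/b'\rceil\le n$. Either product then consists of $O(n/k)$ products of order $O(k)$, at a total cost of
\[
\tO(nk^{\omega-1}b')=\tO(n^2Lk^{\omega-2})\le\tO(n^\omega L).
\]
Reassembling the pieces costs $\tO(n^2L)$.
\end{proof}

The next lemma solves well conditioned systems to high precision.

\begin{lemma}\label{lem:lift}
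Let $C$ be a symmetric integer matrix of order $n$ with $2^{-O(L)}I\preceq C\preceq2^{O(L)}I$. Let $L\le b=O(nL)$, and let $B$ be an integer matrix with $O(nL/b)$ columns and $O(L)$-bit entries. Then $C^{-1}B$ can be computed within $2^{-b}$ in $\tO(n^\omega L)$ bit operations.
\end{lemma}
\begin{proof}
For integer matrices, write $R\equiv R'$ if $C^{-1}(R-R')$ is an integer matrix. Compute $C^{-1}$ to $O(L)$ bits by Lemma \ref{lem:inv}. For an $L$-thin integer matrix $R$, one product then gives an integer matrix $Q$ whose entries are within $1$ of those of $C^{-1}R$. Put $\operatorname{red}(R)=R-CQ$. Then $\operatorname{red}(R)\equiv R$, and the entries of $\operatorname{red}(R)$ are bounded by $n\|C\|$.

If $E\equiv2^aI$, then $ER\equiv2^aR$ for every integer matrix $R$. Hence
\[
E_0=\operatorname{red}(2^LI),\qquad E_{h+1}=\operatorname{red}(E_h^2)
\]
satisfy $E_h\equiv2^{2^hL}I$. Starting from $R_0=B$, define
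\[
[R_{2^h},\dots,R_{2^{h+1}-1}]=\operatorname{red}\big(E_h\,[R_0,\dots,R_{2^h-1}]\big),\qquad h=0,1,\dots
\]
Then $R_i\equiv2^{iL}B$, and all these matrices have $O(L)$-bit entries. Consequently $V_i=C^{-1}(2^LR_i-R_{i+1})$ is an integer matrix with $O(L)$-bit entries. It is found exactly by multiplying with the approximate inverse and rounding. By telescoping,
\[
C^{-1}B=\sum_{i<s}2^{-(i+1)L}V_i+2^{-sL}C^{-1}R_s .
\]
The last term is below $2^{-b}$ for some $s=b/L+O(1)$. The matrices $R_0,\dots,R_s$ have $O(n)$ columns together. So the computation needs $O(\log n)$ products of $L$-thin matrices.
\end{proof}

\begin{proposition}\label{prop:A}
For nonsingular $F$, Algorithm $A$ takes $\tO(n^\omega L)$ bit operations. Within the same bound one can decide deterministically whether a given $F$ is singular.
\end{proposition}
\begin{proof}
By \eqref{eq:ind3}, $H_j$ and $P_j$ are $L$-thin, and Lemma \ref{lem:mark} covers step 1. For step 2 put
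\[
C=P_j+G_jG_j^\top,\qquad X=C^{-1}G_j,\qquad K=I-(1-\tau_j)G_j^\top X .
\]
Then $\tau_jI\preceq K\preceq I$ and $(P_j+\tau_jG_jG_j^\top)X=G_jK$. Hence $Y_j^*=H_j^\top XK^{-1}$. All three factors have norm at most $2^{O(b_j)}$, so $O(b_j)$ correct bits of $X$ determine $Y_j^*$ within $1/2$.

By \eqref{eq:ind2}, Lemma \ref{lem:lift} supplies these bits. Lemma \ref{lem:inv} inverts $K$ at cost $\tO(k_j^\omega b_j)\le\tO(n^\omega L)$. Lemma \ref{lem:thin} covers the products, including $H_jY_j$. There are $O(\log n)$ levels.

For arbitrary $F$, run the algorithm and then apply Lemma \ref{lem:inv} to $P_J$. Allow only the number of operations that suffices for nonsingular input. If a matrix $X$ is returned, test exactly whether $\|X^\top P_JX-I\|_F<1$. The test succeeds for nonsingular $F$, by \eqref{eq:ind2}. It cannot succeed for singular $F$, because $P_J=FW_JW_J^\top F^\top$ is then singular.
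\end{proof}

We can now remove the assumption of good conditioning from Lemma \ref{lem:lift}.

\begin{proposition}\label{prop:solve}
Let $F\in\mathbb Z^{n\times n}$ satisfy $\|F\|\le2^L$ and $\|F^{-1}\|\le2^b$, where $L\le b=O(nL)$. Let $B$ be as in Lemma \ref{lem:lift}. Then $\textsf{LSOLVE}(F,B,b)$ takes $\tO(n^\omega L)$ bit operations.
\end{proposition}
\begin{proof}
Run Algorithm $A$ up to the first level $j$ with $b_j\ge b$ or $j=J$. Then $b_j=O(b)$ and $r_j(F)=0$, so $P_j\succeq\eta_jI$ by \eqref{eq:ind1}. Since $FW_jH_j^\top=P_j$,
\[
F^{-1}B=[I,Y_0]\cdots[I,Y_{j-1}]\,H_j^\top P_j^{-1}B .
\]
By \eqref{eq:ind3} it suffices to know $P_j^{-1}B$ to $O(b)$ bits, which Lemma \ref{lem:lift} provides. Apply the other factors exactly, from right to left. Every intermediate result is $b$-thin, and $Y_i$ is $b_i$-thin with $b_i=O(b)$. So Lemma \ref{lem:thin} applies to each product.
\end{proof}

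\begin{theorem}\label{thm:main}
Let $A$ be a symmetric $n\times n$ matrix with $\ell$-bit integer entries, and let $p\ge1$ be an integer. A deterministic algorithm with
\[
\tO\big(n^\omega(\ell+p)\big)
\]
bit operations either reports correctly that $A$ is singular, or returns numbers $\tilde\lambda_1,\dots,\tilde\lambda_n$ with $|\tilde\lambda_m-\lambda_m|\le2^{-p}|\lambda_m|$ for all $m$.
\end{theorem}
\begin{proof}
Take $L=\ell+p+\lceil\log n\rceil^3$, so that $\|A\|\le2^L$. Test for singularity by Proposition \ref{prop:A}, and run Algorithm $B$ if $A$ is nonsingular. Theorem \ref{thm:conv} gives the accuracy. It remains to bound the cost of steps 2--5.

On level $j$ we solve systems with the matrices $A+\ii G_jG_j^\top$, $F_j$ and $F_{j+1}$. The first is treated as a real integer matrix of order $2n$. Each system has $O(k_j)$ right-hand sides, and each inverse has norm at most $2^{O(b_j)}$ by Lemma \ref{lem:shift}. Proposition \ref{prop:solve}, with $L$ replaced by a constant multiple, gives the solutions to $O(b_j)$ bits at cost $\tO(n^\omega L)$. Lemma \ref{lem:thin} covers $Z_j^\top Z_j$.

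Every eigenvalue problem on level $j$ has the form $Sy=\theta My$, with order $O(k_j)$ and
\[
\|S\|,\ \|M\|,\ \|M^{-1}\|\le2^{O(b_j)} .
\]
For $M=Z_j^\top Z_j$ the last bound follows from $\|Z_jy\|\ge\|y\|/\|F_j\|$. The required tolerance is at least $2^{-O(b_j)}$. In step 3 this follows from the bounds for $F_0^{-1}$ and $S_j^{-1}$, and in steps 4 and 5 from $p\le L$.

To perform \textsf{ESOLVE}, take approximations of $S$ and $M$ with $O(b_j)$ correct bits. Compute $X$ with $X^\top MX$ close to $I$ by Lemma \ref{lem:inv}, and apply Lemma \ref{lem:eig} to $X^\top SX$. The matrix $M^{1/2}X$ is close to an orthogonal matrix. So Weyl's inequality shows that all errors are amplified by at most $2^{O(b_j)}$, and a precision of $O(b_j)$ bits suffices. The cost is $\tO(k_j^\omega b_j)\le\tO(n^\omega L)$. Summing over the levels completes the proof.
\end{proof}

For singular matrices we use the following result.

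\begin{proposition}[\cite{St09}]\label{prop:rank}
The rank of an $n\times n$ matrix with $\ell$-bit integer entries can be computed by a Las Vegas algorithm in an expected number of $\tO(n^\omega\ell)$ bit operations.
\end{proposition}

\begin{theorem}\label{thm:inertia}
Let $A$ be a symmetric $n\times n$ matrix with $\ell$-bit integer entries.
\begin{enumerate}
\item Positive definiteness of $A$ can be decided deterministically in $\tO(n^\omega\ell)$ bit operations. If $A$ is nonsingular, its inertia can be computed deterministically within the same bound.
\item For every $A$, the inertia can be computed by a Las Vegas algorithm in an expected number of $\tO(n^\omega\ell)$ bit operations. In particular, positive semidefiniteness can be decided at this cost.
\end{enumerate}
\end{theorem}
\begin{proof}
The first part is Theorem \ref{thm:main} with $p=1$.

For the second part, compute the rank $r$ by Proposition \ref{prop:rank}. We may assume $r\ge2$, since a matrix of rank at most one has the sign of its trace. Choose a random prime $q$ with $O(\log(n\ell))$ bits. Find the index set $\cM$ of a column basis of $A$ modulo $q$, using $O(n^\omega)$ field operations \cite{IMH}. Repeat until $|\cM|=r$. A fixed nonzero minor of order $r$ has $O(n(\ell+\log n))$ prime factors, so the range of $q$ can be chosen such that each trial succeeds with probability at least $1/2$.

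For a symmetric matrix over a field, the principal submatrix indexed by a column basis is nonsingular. Hence $A'=G_\cM^\top AG_\cM$ is nonsingular modulo $q$, and therefore over $\mathbb Q$. Its Schur complement in $A$ vanishes because $|\cM|=r$. So the inertia of $A$ is that of $A'$ together with $n-r$ zeros, and the first part applies to $A'$.
\end{proof}

\section{Examples}
The results above are complexity bounds, and we report no numerical experiments. The following examples illustrate their scope.

{\bf Example 1.} Let $B$ be the upper bidiagonal matrix of order $m\ge2$ with diagonal entries $1$ and superdiagonal entries $-2^\ell$. Its inverse has an entry $2^{(m-1)\ell}$. So
\[
\begin{pmatrix}0&B\\B^\top&0\end{pmatrix}
\]
has two eigenvalues of opposite sign and modulus at most $2^{-(m-1)\ell}$. A direct sum of $n/(2m)$ copies has $n/m$ such eigenvalues. Thus, for $\ell\ge\lceil\log n\rceil^3$, the balance between dimension and precision in Lemma \ref{lem:count} is sharp up to a constant. For $m=n/2$, an absolute error bound separates the two smallest eigenvalues from zero only at a precision of $\Omega(n\ell)$ bits.

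{\bf Example 2.} Let $a$ and $b>0$ be integers with $O(\ell)$ bits. The inertia of $bA-aI$ gives the exact numbers of eigenvalues of $A$ below, at and above $a/b$. Likewise, if $A$ is the adjacency matrix of a $d$-regular graph, then $\nu(4(d-1)I-A^2)$ counts its eigenvalues of modulus above $2\sqrt{d-1}$. So the Ramanujan property can be decided exactly in an expected number of $\tO(n^\omega)$ bit operations.

{\bf Example 3.} Let $F$ be a nonsingular integer matrix, not necessarily symmetric. Apply Theorem \ref{thm:main} to the symmetric matrix with off-diagonal blocks $F$ and $F^\top$. This gives all singular values of $F$ with relative error $2^{-p}$, deterministically and in $\tO(n^\omega(\ell+p))$ bit operations, whatever the condition number.

\section{Concluding remarks}
We have reduced the inertia of a symmetric integer matrix to matrix multiplication in the bit model (Theorem \ref{thm:inertia}). For nonsingular matrices the reduction is deterministic and also gives all eigenvalues to high relative accuracy (Theorem \ref{thm:main}). It follows the multilevel correction principle, with precision in the role of mesh refinement.

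Some questions are not answered here. For singular matrices we obtain the inertia, but not relative approximations of the nonzero eigenvalues, and the reduction to the nonsingular case uses randomization. The method does not compute the characteristic polynomial in $\tO(n^\omega\ell)$ bit operations, since that would require $p$ of the order of $n\ell$. Finally, the constants and logarithmic factors have not been optimized, and we make no claim about practical speed.

\end{document}
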